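\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}

\newcommand{\lev}{\operatorname{lev}}

\title{Tight Randomized Lower Bounds for Page Migration via Duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\thispagestyle{empty}

\begin{abstract}
In this paper, we determine the optimal competitive ratio of randomized algorithms for online Page Migration in general
networks, for every page size $D$. The ratio is an explicit rational number $c_D$, which equals $2.8$ for $D=1$ and tends to
$\frac{3+\sqrt5}{2}\approx 2.618$ as $D$ grows. This shows that the counter-based approach proposed by Westbrook in the early
1990s is optimal. The best previous lower bound that we are aware of is $2+\frac{1}{2D}$. We also prove a lower bound of
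$2+\sqrt3-O(1/D)$ against deterministic algorithms. For large $D$, this raises the known lower bound from just above $3$ to
about $3.732$, while the best known upper bound is $4$.

We present our proofs in the duality framework of Azar, Cohen and Roytman: we describe the behavior of an arbitrary algorithm on a family
of inputs by a linear program, and we write down a solution to its dual. The new ingredient is a family of networks in which
every possible input has a private path. The offline solution travels along this path and stays close to all requests, whereas
an online algorithm cannot tell which of the paths to use.
\end{abstract}

\section{Introduction}
In this work, we find the best competitive ratio that randomized algorithms can achieve for
the Page Migration problem (also known as file migration). The problem was introduced by Black and Sleator~\cite{BS89}, and it
is one of the basic models of online data management. A network is a finite metric space $(X,d)$. It holds a single copy of a
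page of integer size $D\ge1$, which starts at a point $a_0$. Requests $r_1,r_2,\ldots\in X$ arrive one at a time. The algorithm
serves $r_t$ from the current location of the page at a cost of $d(a_{t-1},r_t)$. It then chooses a new location $a_t$ and pays
$D\cdot d(a_{t-1},a_t)$. The goal is to minimize the total cost.

We write $ALG(\sigma)$ for the cost of an algorithm on a request sequence $\sigma$, and $OPT(\sigma)$ for the least cost that
can be achieved when $\sigma$ is known in advance. An algorithm is \emph{$c$-competitive} on a network if there is a constant
$\beta$ with $\mathbb{E}[ALG(\sigma)]\le c\cdot OPT(\sigma)+\beta$ for all $\sigma$. The constant $\beta$ may depend on the
network and on $D$. For randomized algorithms the adversary is oblivious (i.e., $\sigma$ does not depend on the random choices).

We present our proofs in the framework of Azar, Cohen and Roytman~\cite{ACR17}. One fixes a family of inputs, records what a
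$c$-competitive algorithm must do on this family as a linear program that minimizes $c$, and certifies a lower bound with a
dual solution. They used it for vector bin packing, ad-auctions and capital investment. In Page Migration, the algorithm may
stand anywhere in the network, so the network has to be designed together with the inputs and the dual solution. We carry this
out for the two standard versions of the problem.

{\bf Randomized Page Migration:} Westbrook~\cite{W94} analyzed a very simple algorithm. It moves the page to the current request
once every $q$ steps, starting from a random offset. Its competitive ratio is at most
$\max\{2+\frac{2D}{q},\,1+\frac{q+1}{2D}\}$, which for the best $q$ tends to $\frac{3+\sqrt5}{2}$ as $D$ grows. A lower bound of
$2+\frac1{2D}$ holds already on two points~\cite{CLRW97}, and it is tight on trees and on uniform
networks~\cite{CLRW97,LRWY99}. To our knowledge, the gap for general networks has remained open since these works (see the
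survey~\cite{B12}). Westbrook's algorithm never looks at a distance, so one might expect that it can be improved. We show that,
once it is allowed to randomize between two consecutive values of $q$, it is optimal for every $D$.

{\bf Deterministic Page Migration:} Black and Sleator~\cite{BS89} proved a lower bound of $3$ and conjectured that it can be
matched on every network. The conjecture is false, but for large $D$ the best lower bound that we are aware of is only about
$3+7.4\cdot10^{-6}$, due to Matsubayashi~\cite{M20}. The best upper bound for large $D$ is $4$, due to Bienkowski, Byrka and
Mucha~\cite{BBM19}. We give a lower bound that tends to $2+\sqrt3$.

\subsection*{Contributions and Techniques}
Let $k=k(D)$ be the largest integer with $k(k+1)\le 2Dk+4D^2$, and define
\begin{equation}\label{eq:cD}
c_D=1+\frac{(k+1)(k+4D)}{k(k+1)+4D^2}.
\end{equation}
For example, $c_1=\frac{14}{5}$, $c_2=\frac{62}{23}$ and $c_3=\frac83$. Since $k/D\to1+\sqrt5$, we have
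$c_D\to\frac{3+\sqrt5}{2}$. We obtain the following lower bounds.

\begin{enumerate}
\item {\bf Randomized Page Migration:} For every $D$, no randomized algorithm achieves a ratio below $c_D$ on all networks
(Theorem~\ref{thm:rand}). This improves on $2+\frac1{2D}$ and matches the upper bound that follows from Westbrook's analysis.
We prove that upper bound in Appendix~\ref{apx:upper} for completeness, and we do not claim it as new.

\item {\bf Deterministic Page Migration:} No deterministic algorithm achieves a ratio below $2+\sqrt3-O(1/D)$ on all networks
(Theorem~\ref{thm:det}). The bound we prove is at least $3.05$ for $D\ge7$ and at least $3.5$ for $D\ge30$. It gives nothing new
for $D\le6$, and it does not close the gap to $4$.
\end{enumerate}
Two remarks help to place these results.
\begin{itemize}
\item {\bf General Networks versus Trees:} We have $c_D>\frac{3+\sqrt5}{2}>2+\frac1{2D}$ for every $D$
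(Appendix~\ref{apx:upper}). Hence, for randomized algorithms, general networks are harder than trees and uniform networks at
every page size.
\item {\bf Additive Term:} For each $D$ and $\epsilon>0$, we build one finite network and prove the lower bound, up to
$\epsilon$, on arbitrarily long sequences in it. An additive constant therefore does not help the algorithm, even if it depends
on the network.
\end{itemize}

The idea behind both bounds is the following. Suppose that the offline page walks along a path, and that each request is issued
at a point that hangs off the path at distance $\ell$. If this were the whole network, then the algorithm would walk along the
path as well. We prevent this by letting the next request be one of many points, and by giving each complete request sequence
its own copy of the path. At any moment, many paths fit the requests seen so far, and almost all of them are about to become
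useless. A wrong path leads to future requests only through past requests. Thus the algorithm pays for two connections of
length $\ell$ whenever it serves a request or catches up with the sequence, where the offline solution pays for at most one.
These are exactly the losses that appear in Westbrook's analysis.

For randomized algorithms, we write a linear program that captures every algorithm on this network. Its dual asks for a
potential function on $X$, which we find by making the constraints tight on the past requests and then extending to all other
points. For deterministic algorithms, the adversary can also detach from its path any request on which the algorithm decides to
stand. A linear program with four variables then suffices.

\subsection*{Related Work}
The framework in which we present our proofs is due to~\cite{ACR17}. In our randomized bound, the dual variables of the competitiveness constraints
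form a distribution over inputs, as in Yao's principle~\cite{Y77}. Linear programs over a family of inputs were also used
in~\cite{EJS09} to obtain optimal ratios for preemptive scheduling. For Page Migration, the work of~\cite{BBM19} used a
factor-revealing linear program to design and analyze an algorithm.

{\bf Randomized Page Migration:} Besides the algorithm described above, the work of~\cite{W94} gave a $3$-competitive algorithm
against adaptive online adversaries, and this is optimal for such adversaries~\cite{BFR95}. Against oblivious adversaries, the
optimal ratio of $2+\frac1{2D}$ was obtained for trees in~\cite{CLRW97} and for uniform networks in~\cite{LRWY99}.

{\bf Deterministic Page Migration:} In~\cite{BS89}, the ratio $3$ was achieved on trees and uniform networks. For general
networks, the upper bound was brought from $7$~\cite{ABF03} to $4.086$~\cite{BCI01} and then to $4$~\cite{BBM19}. For $D=1$,
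a lower bound of $\frac{85}{27}$ was given in~\cite{CLRW97} and improved to $3.1639$ in~\cite{M08}. The work of~\cite{M20} was
the first to exceed $3$ by a constant for all $D$.

The construction closest to ours also appears in~\cite{BBM19}. There, a lower bound of $4.086$ is proved for algorithms that
work in phases of a fixed length, against an adversary that may change the network between phases. That proof uses a bipartite
gadget in which a group of requests has many approximate centers, and the offline page is placed at one that is far from the
algorithm. Section~\ref{sec:det} relies on the same idea. Our bounds hold for all algorithms, and the network never changes.

\section{Networks with Hidden Paths}\label{sec:net}
In this section, we describe the networks used in both lower bounds. The construction takes three positive numbers
$\ell$, $v$ and $\Delta$, along with the following data:
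\begin{itemize}
\item a finite rooted tree whose leaves all have depth $T$, and whose nodes we call \emph{terminals};
\item a \emph{level} $\lev(u)\in\{0,\ldots,T\}$ for each terminal $u$, which never decreases from a parent to a child;
\item for each leaf $f$, a set $A_f$ of terminals that lie on the path from the root to $f$.
\end{itemize}
We build a weighted graph that contains the terminals as vertices. For each leaf $f$, we add a path on new vertices
$o_{f,0},\ldots,o_{f,T}$ whose edges have length $v$, and we call it the \emph{spine} of $f$. We join each $u\in A_f$ to
$o_{f,\lev(u)}$ by an edge of length $\ell$, which we call a \emph{leg}. There are no other edges. In particular, the edges of the
tree are not edges of the graph.

Let $X$ be the vertex set, and let $\delta$ be the shortest-path distance (which is infinite between different components). Our
network is $X$ with the metric
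$$d(a,b)=\min\{\delta(a,b),\Delta\}.$$
The \emph{region} $Z(u)$ of a terminal $u$ consists of the terminals in the subtree rooted at $u$, together with the spines of the
leaves of this subtree. Different children of a terminal have disjoint regions. The following claim says that a region can only be
entered through an earlier terminal.

\begin{claim}\label{cla:sep}
Let $u$ be a terminal, and let $W(u)$ be the set of proper ancestors of $u$ that belong to $A_f$ for some leaf $f\in Z(u)$. For
every $a\in X\setminus Z(u)$,
$$\delta(a,u)\ \ge\ \min_{w\in W(u)}\Big\{\delta(a,w)+2\ell+v\cdot\big(\lev(u)-\lev(w)\big)\Big\},$$
where a minimum over the empty set is infinite.
\end{claim}
\begin{proof}
A terminal in $Z(u)$ is adjacent only to spines of leaves in its own subtree, and these spines lie in $Z(u)$. Hence, every edge
that leaves $Z(u)$ is a leg from a spine in $Z(u)$ to a terminal in $W(u)$. It follows that every path from $a$ to $u$ visits some
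$w\in W(u)$.

Consider the part of the path from $w$ to $u$. Its first and last edges are legs, and they are different edges because no two
terminals are adjacent. Give the vertex $o_{f,i}$ level $i$. A leg joins vertices of equal level, and a spine edge changes the
level by one. So this part also contains at least $\lev(u)-\lev(w)$ spine edges.
\end{proof}

\section{Randomized Page Migration}\label{sec:rand}
In this section, we prove the tight lower bound against an oblivious adversary. Recall that $k$ and $c_D$ are defined
in~\eqref{eq:cD} and the line before it. We set
$$\ell=\frac{k(k+1)}{4D},\qquad \lambda=2\ell+D+k+1.$$
As we will see, $\lambda$ is the cost of the algorithm per request and $\ell+D$ is that of the offline solution. Note that
\begin{equation}\label{eq:ratio}
\frac{\lambda}{\ell+D}=1+\frac{\ell+k+1}{\ell+D}=c_D.
\end{equation}

\begin{theorem}\label{thm:rand}
For every integer $D\ge1$ and every $\epsilon>0$, there is a finite network on which no randomized Page Migration algorithm is
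$(c_D-\epsilon)$-competitive.
\end{theorem}
\begin{proof} $ $

\textbf{Sequence definition:}
Let $M$ and $T$ be large integers. We apply the construction of Section~\ref{sec:net} to the complete $M$-ary tree of depth $T$.
The level of a terminal is its depth, and $A_f$ contains all terminals on the path from the root to $f$. We use the above value of
$\ell$, with $v=1$ and $\Delta=\lambda$. The initial location $a_0$ is arbitrary.

A \emph{round} requests the $T+1$ terminals on a path from the root to a leaf $f$, in this order. Let $\Sigma$ be the set of all
sequences that consist of $N$ rounds. Each of them has length $n=N(T+1)$. In a round, an offline solution can serve the root from
wherever it is, move to $o_{f,1}$, and then serve the terminal of depth $t$ from $o_{f,t}$ for $t=1,\ldots,T$. All distances are at
most $\lambda$, so every $\sigma\in\Sigma$ satisfies
$$OPT(\sigma)\le U:=N\big((D+1)\lambda+T(\ell+D)\big).$$

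In what follows, $h$ ranges over the nonempty prefixes of sequences in $\Sigma$. We write $r(h)$ for the last request of $h$, and
$h\preceq\sigma$ if $h$ is a prefix of $\sigma$. We let $C(h)$ be the set of prefixes that extend $h$ by one request. There is only
one prefix of length one, which we denote by $h_1$.

\textbf{The primal linear program:}
Fix an algorithm that is $c$-competitive with additive constant $\beta$.
\begin{itemize}
\item $x_{h,a,b}$ -- the probability that, on input $h$, the algorithm serves the last request from $a$ and then moves the page
to $b$ (possibly $b=a$).
\item $c$ -- the competitive ratio.
\end{itemize}
Let $\kappa_h(a,b)=d(a,r(h))+D\cdot d(a,b)$ be the cost of such a step. Each constraint below is named after its dual variable.
\begin{align*}
\text{min } & c\\
\text{s.t.: } & \sum_{b}x_{h_1,a,b}=\mathbf 1[a=a_0] &&\text{constraint $y_{h_1,a}$} &&\forall a\in X\\
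& \sum_{b}x_{h',a,b}=\sum_b x_{h,b,a} &&\text{constraint $y_{h',a}$} &&\forall h,\ h'\in C(h),\ a\in X\\
& \sum_{h\preceq\sigma}\sum_{a,b}\kappa_h(a,b)\,x_{h,a,b}\le c\cdot U+\beta &&\text{constraint $z_\sigma$} &&\forall\sigma\in\Sigma\\
& c,\ x_{h,a,b}\ge0 && &&\forall h,\ a,b\in X.
\end{align*}
The constraints $y_{h',a}$ hold because the algorithm is online: the distribution of the page after $h$ does not depend on the next
request. The constraints $z_\sigma$ follow from competitiveness and $OPT(\sigma)\le U$.

\textbf{The dual linear program:}
\begin{align*}
\text{max } & y_{h_1,a_0}-\beta\sum_{\sigma}z_\sigma\\
\text{s.t.: } & U\sum_\sigma z_\sigma\le1 &&\text{constraint $c$}\\
& y_{h,a}-\sum_{h'\in C(h)}y_{h',b}\le\kappa_h(a,b)\sum_{\sigma\succeq h}z_\sigma &&\text{constraint $x_{h,a,b}$} &&\forall h,\ a,b\in X\\
& z_\sigma\ge0 && &&\forall\sigma\in\Sigma.
\end{align*}
The variables $y_{h,a}$ may have either sign.

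\textbf{Intuition for the dual variables assignment:}
By symmetry, we give all sequences the same weight. Then $y_{h,a}$ measures the future cost of an algorithm that stands at $a$.
Suppose for a moment that the algorithm only stands on past requests. If it stands on a request that was issued $j$ steps before the
latest one, then the next request costs $2\ell+j+1$. An algorithm that moves to the latest request every $q$ steps pays, per request,
\begin{equation}\label{eq:period}
2\ell+D+\frac{q+1}{2}+\frac{2\ell D}{q}.
\end{equation}
We chose $\ell$ so that this is minimized by both $q=k$ and $q=k+1$, and the minimum is $\lambda$. For the constraints to be tight
along such a strategy, the future cost must grow by $\lambda-(2\ell+j+1)=D+k-j$ when the age goes from $j$ to $j+1$. This determines
the potential on the past requests. At any other point, we use the cost of first moving to the best past request. The verification
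below makes no assumption about where the algorithm stands.

\textbf{Formal feasible dual variables assignment:}
For integers $j\ge0$, let $\psi(j)=\sum_{i=0}^{j-1}\max\{k-i,0\}$. This function is non-decreasing, and
\begin{equation}\label{eq:psi}
\psi(0)=0,\qquad \psi(j+1)-\psi(j)\ge k-j,\qquad \psi(j)\le\frac{k(k+1)}2=2\ell D.
\end{equation}
For a terminal $u$ whose path from the root is $u_0,\ldots,u_t=u$, and for $a\in X$, define
$$F_u(a)=\min_{0\le s\le t}\Big\{D\big(\delta(a,u_s)+t-s\big)+\psi(t-s)\Big\},\qquad \Phi_u(a)=\min\{F_u(a),D\lambda\}.$$
The graph is connected, so $F_u$ is finite. It is $D$-Lipschitz with respect to $\delta$, and $0\le\Phi_u\le D\lambda$. Therefore,
\begin{equation}\label{eq:lip}
\Phi_u(a)-\Phi_u(b)\le D\cdot d(a,b)\qquad\forall a,b\in X.
\end{equation}

The main step is to show that, for every child $u'$ of $u$,
\begin{equation}\label{eq:step}
d(a,u')+\Phi_{u'}(a)\ \ge\ \Phi_u(a)+\lambda\qquad\forall a\in X\setminus Z(u').
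\end{equation}
Fix such a point $a$. For $0\le s\le t$, let $G_s=\delta(a,u_s)+t-s$, and let $g=\min_sG_s$. By Claim~\ref{cla:sep},
\begin{equation}\label{eq:far}
\delta(a,u')\ge g+1+2\ell.
\end{equation}
In the minimum that defines $F_{u'}(a)$, the term of $u'$ is $D\delta(a,u')\ge D+Dg+2\ell D$. By the last part of~\eqref{eq:psi},
this is at least the term of an index $s\le t$ with $G_s=g$. Hence,
$$F_{u'}(a)=D+\min_{0\le s\le t}\big\{DG_s+\psi(t+1-s)\big\}.$$
Let $s^*$ be the largest index that attains this minimum, and let $j=t-s^*$. Since $F_u(a)\le DG_{s^*}+\psi(j)$, we get
\begin{equation}\label{eq:grow}
F_{u'}(a)-F_u(a)\ \ge\ D+\psi(j+1)-\psi(j)\ \ge\ D+\max\{k-j,0\}.
\end{equation}
An index $s>s^*$ has $\psi(t+1-s)\le\psi(t+1-s^*)$ and does not attain the minimum, so $G_s>G_{s^*}$. Thus $g=G_s$ for some
$s\le s^*$, which gives $g\ge t-s\ge j$. Adding~\eqref{eq:far} and~\eqref{eq:grow} now yields
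\begin{equation}\label{eq:uncapped}
\delta(a,u')+F_{u'}(a)-F_u(a)\ \ge\ (j+1+2\ell)+(D+k-j)=\lambda.
\end{equation}
It remains to pass from $\delta$ and $F$ to $d$ and $\Phi$. If $\delta(a,u')\ge\lambda$, then $d(a,u')=\lambda$, and
$\Phi_{u'}(a)\ge\Phi_u(a)$ by~\eqref{eq:grow}. Otherwise, $d(a,u')=\delta(a,u')$ and $F_{u'}(a)\le D\delta(a,u')<D\lambda$. In this
case $\Phi_{u'}(a)=F_{u'}(a)$ and $\Phi_u(a)\le F_u(a)$, so we can apply~\eqref{eq:uncapped}. In both cases, \eqref{eq:step} follows.

Next, for $2\le i\le n$, let
$$\gamma_i=\begin{cases}-D\lambda&\text{if the $i^{th}$ request starts a round},\\[2pt]
\lambda-\frac{(D+1)\lambda}{M}&\text{otherwise}.\end{cases}$$
For every prefix $h$ with $|h|<n$ and every $b\in X$, we have
\begin{equation}\label{eq:avg}
\frac1{|C(h)|}\sum_{h'\in C(h)}\Big(d(b,r(h'))+\Phi_{r(h')}(b)\Big)\ \ge\ \Phi_{r(h)}(b)+\gamma_{|h|+1}.
\end{equation}
Indeed, if $r(h)$ is a leaf, then the right hand side is at most $0$. Otherwise, $b$ lies in the region of at most one of the $M$
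children of $r(h)$. The term of this child is at least $0\ge\Phi_{r(h)}(b)+\lambda-(D+1)\lambda$, and~\eqref{eq:step} applies to all
other children.

We can now state the assignment. Let $\pi(h)$ be the fraction of sequences in $\Sigma$ that start with $h$, and let
$\Gamma_i=-D\lambda+\sum_{i<i'\le n}\gamma_{i'}$. We set
$$z_\sigma=\frac1{U\,|\Sigma|},\qquad y_{h,a}=\frac{\pi(h)}{U}\Big(d(a,r(h))+\Phi_{r(h)}(a)+\Gamma_{|h|}\Big).$$
Constraint $c$ holds with equality. For constraint $x_{h,a,b}$, note that $\sum_{\sigma\succeq h}z_\sigma=\pi(h)/U$, and that
$\pi(h')=\pi(h)/|C(h)|$ for $h'\in C(h)$. If $|h|<n$, then~\eqref{eq:avg} and~\eqref{eq:lip} give
$$y_{h,a}-\sum_{h'\in C(h)}y_{h',b}\ \le\ \frac{\pi(h)}U\Big(d(a,r(h))+\Phi_{r(h)}(a)-\Phi_{r(h)}(b)\Big)\ \le\ \frac{\pi(h)}U\,\kappa_h(a,b).$$
If $|h|=n$, then $C(h)$ is empty, and the constraint holds because $\Phi_{r(h)}(a)+\Gamma_n\le0$.

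\textbf{Evaluating the goal function:}
Of the requests $2,\ldots,n$, exactly $N-1$ start a round and $NT$ do not. Hence,
$\Gamma_1=N\big(T\lambda(1-\frac{D+1}M)-D\lambda\big)$. Since $\pi(h_1)=1$, weak duality gives
$$c\ \ge\ \frac{\Gamma_1-\beta}{U}=\frac{T\lambda\left(1-\frac{D+1}{M}\right)-D\lambda-\beta/N}{T(\ell+D)+(D+1)\lambda}.$$
The network, and hence $\beta$, does not depend on $N$, so we may let $N\to\infty$. As $M,T\to\infty$, the resulting bound tends to
$\frac{\lambda}{\ell+D}$, which is $c_D$ by~\eqref{eq:ratio}. In particular, it exceeds $c_D-\epsilon$ for suitable $M$ and $T$.
\end{proof}

\section{Deterministic Page Migration}\label{sec:det}
In this section, the adversary knows where the algorithm's page is. It uses this knowledge in two ways. It advances along its spine
only when the algorithm has come close to a recent request. In addition, when the algorithm stands on a past request, the adversary
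continues with a spine that has no leg to this request. The offline solution then pays more for one request, which is negligible
when $D$ is large.

\begin{theorem}\label{thm:det}
For every integer $D\ge1$, every $v\in(0,1]$ and every $\epsilon>0$, there is a finite network on which no deterministic Page
Migration algorithm is $(\rho-\epsilon)$-competitive, where
$$\rho=\min\left\{3+v,\ \frac{D(2+v)}{Dv+(2+v)^2}\right\}.$$
In particular, $v=\sqrt3-1$ gives $\rho=\dfrac{2+\sqrt3}{1+(5+3\sqrt3)/D}$.
\end{theorem}
The two numerical bounds in the introduction are obtained with $v=\frac1{20}$ and $v=\frac12$.

\begin{proof} $ $

\textbf{Sequence definition:}
We apply the construction of Section~\ref{sec:net} with $\ell=1$, the given $v$, and $\Delta=3+v$. The tree has a large depth $T$, and
its root has level $0$. A terminal $u$ of depth less than $T$ has one child for each label $(i,b,q)$, where $i\in\{1,2\}$,
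$b\in\{0,1\}$, and $q$ is either $\bot$ or a non-root terminal on the path from the root to $u$ (including $u$). This child has level
$\lev(u)+b$. If $q\ne\bot$, we say that the child \emph{drops} $q$. For a leaf $f$, the set $A_f$ consists of the non-root terminals on
the path to $f$ that are not dropped by any terminal on this path.

Every edge at a terminal has length $1$, and all edges have length at least $v$. Hence, for a terminal $w$ and a point $a\ne w$,
\begin{equation}\label{eq:gap}
d(a,w)=1\qquad\text{or}\qquad d(a,w)\ge1+v.
\end{equation}

The input consists of $N$ rounds. In each round, the adversary descends from the root $r_0$, which is not requested, and requests
terminals $r_1,\ldots,r_T$. We write $a_t$ for the location of the algorithm just before $r_{t+1}$, and $a_T$ for its location at the
end of the round. A \emph{phase} is a maximal block of requests of the round that have the same level. The request $r_{t+1}$ is the
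child of $r_t$ whose label is chosen as follows.
\begin{itemize}
\item $b=1$ if $d(a_t,r_s)\le1$ for some $1\le s\le t$ with $\lev(r_s)=\lev(r_t)$, and $b=0$ otherwise.
\item $q=a_t$ if $a_t\in\{r_1,\ldots,r_t\}$ and $a_t$ has not yet been dropped in this round, and $q=\bot$ otherwise.
\item $i$ is chosen so that $a_t\notin Z(r_{t+1})$. This is possible since the two candidates have disjoint regions.
\end{itemize}

We first show that every request costs the algorithm exactly $3+v$. Let $w\in W(r_{t+1})$. Then $w$ is one of $r_1,\ldots,r_t$, and it is
not dropped by any of $r_1,\ldots,r_{t+1}$. By the choice of $q$, we have $w\ne a_t$, and so $\delta(a_t,w)\ge1$. If
$\lev(w)<\lev(r_{t+1})$, then the term of $w$ in Claim~\ref{cla:sep} is at least $1+2+v$. Otherwise, $b=0$ and $\lev(w)=\lev(r_t)$. Then
$\delta(a_t,w)\ge1+v$ by the choice of $b$ and~\eqref{eq:gap}, and the term is again at least $3+v$. Therefore,
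\begin{equation}\label{eq:always}
d(a_t,r_{t+1})=3+v.
\end{equation}

Over all $N$ rounds, let $P$ be the number of steps with $b=1$, let $E$ be the number of steps with $q\ne\bot$, and let $L$ be the total
distance that the algorithm's page travels. By~\eqref{eq:always}, the algorithm pays $(3+v)NT+DL$. We bound $L$ in two ways.

Suppose that $b=1$ is chosen for $r_{t+1}$. Then the phase that ends with $r_t$ contains a request $r_s$ with $d(a_t,r_s)\le1$, while
$d(a_{s-1},r_s)=3+v$. So the page travels at least $2+v$ in the steps $s,\ldots,t$, all of which belong to this phase. This gives
$L\ge(2+v)P$.

Suppose that $r_{t+1}$ drops $a_t=r_s$. Then $a_{t-1}\ne a_t$. For $s=t$ this follows from~\eqref{eq:always}, and for $s<t$ it holds because
otherwise $r_s$ would have been dropped earlier. By~\eqref{eq:gap}, the page travels at least $1$ in step $t$. This gives $L\ge E$.

Now consider a round that ends at the leaf $f$. An offline solution serves $r_1$ from wherever it is and moves to the spine of $f$, at a
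total cost of at most $(D+1)\Delta$. It then serves each later request $r_t$ from $o_{f,\lev(r_t)}$. It pays at most $1$ for a request in
$A_f$, at most $3+v$ for a dropped request, and at most $Dv$ for each change of level. With $\eta=(D+1)\Delta/T$, we obtain
$$OPT\le U:=(1+\eta)NT+Dv\,P+(2+v)E.$$

\textbf{The primal linear program:}
\begin{itemize}
\item $x_1=NT/U$ -- the normalized number of requests.
\item $x_2=P/U$ -- the normalized number of level changes.
\item $x_3=E/U$ -- the normalized number of dropped requests.
\item $x_4=L/U$ -- the normalized distance traveled by the algorithm.
\end{itemize}
If the algorithm is $c$-competitive with additive constant $\beta$, then $c+\beta/U$ is at least the value of the following program.
\begin{align*}
\text{min } & (3+v)x_1+Dx_4\\
\text{s.t.: } & (1+\eta)x_1+Dv\,x_2+(2+v)x_3=1 &&\text{constraint $z$}\\
& x_4\ge(2+v)x_2 &&\text{constraint $y_1$}\\
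& x_4\ge x_3 &&\text{constraint $y_2$}\\
& x_1,x_2,x_3,x_4\ge0.
\end{align*}

\textbf{The dual linear program:}
\begin{align*}
\text{max } & z\\
\text{s.t.: } & (1+\eta)z\le3+v &&\text{constraint $x_1$}\\
& Dv\,z\le(2+v)y_1 &&\text{constraint $x_2$}\\
& (2+v)z\le y_2 &&\text{constraint $x_3$}\\
& y_1+y_2\le D &&\text{constraint $x_4$}\\
& y_1,y_2\ge0.
\end{align*}

\textbf{Intuition for the dual variables assignment:}
The variables $y_1$ and $y_2$ split the algorithm's movement cost between level changes and dropped requests. For large $D$, almost all of
it goes to $y_1$. The algorithm then faces a ratio of $3+v$ if it stays where it is, and a ratio of $\frac{2+v}{v}$ if it follows the
requests. These two ratios are equal when $v=\sqrt3-1$.

\textbf{Formal feasible dual variables assignment:}
$$z=\min\left\{\frac{3+v}{1+\eta},\ \frac{D(2+v)}{Dv+(2+v)^2}\right\},\qquad y_1=\frac{Dv\,z}{2+v},\qquad y_2=(2+v)z.$$
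Constraints $x_2$ and $x_3$ hold with equality, and constraint $x_1$ holds by the first term in the definition of $z$. Constraint $x_4$ holds
by the second term, since $y_1+y_2=z\cdot\frac{Dv+(2+v)^2}{2+v}$.

\textbf{Evaluating the goal function:}
By weak duality, $c\ge z-\beta/U$. Since $U\ge NT$ and the network does not depend on $N$, letting $N\to\infty$ gives $c\ge z$. Finally,
$\eta\to0$ as $T\to\infty$, so $z>\rho-\epsilon$ for a suitable $T$.
\end{proof}

\section{Conclusions}
We show that the optimal randomized competitive ratio for Page Migration in general networks is $c_D$ for every page size, and that it tends
to $\frac{3+\sqrt5}2$. The proof is a dual solution on a network that hides the path of the offline page. The same networks show that, for
large page sizes, the optimal deterministic ratio lies between $2+\sqrt3-o(1)$ and $4$. Its exact value remains open. Our networks are very
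large, and it would also be interesting to know how quickly the optimal randomized ratio approaches $c_D$ as the number of points grows.

\newpage
\appendix
\section*{Appendix}
\section{The Matching Upper Bound}\label{apx:upper}
In this section, we show that the ratio $c_D$ can be achieved on every network, with no additive constant. The periodic algorithm and its
guarantee are due to Westbrook~\cite{W94}.

\textbf{The algorithm with period $q$:}
Choose $i\in\{0,\ldots,q-1\}$ uniformly at random. After serving $r_t$, move the page to $r_t$ if $t\equiv i\pmod q$. We set $r_t=a_0$ for
$t\le0$. Then $r_t$ is served from $r_{t-j}$, where $j$ is uniform in $\{1,\ldots,q\}$. With probability $\frac1q$, the page then moves from
$r_{t-q}$ to $r_t$, and otherwise it stays.

Let $p_t$ be the point from which an optimal solution serves $r_t$, with $p_t=a_0$ for $t\le1$. For a sequence of length $n$, let
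$S=\sum_{t=1}^nd(p_t,r_t)$ and $V=\sum_{t=1}^{n-1}d(p_t,p_{t+1})$, so that $OPT=S+DV$. By the triangle inequality,
$$d(r_{t-j},r_t)\le d(r_{t-j},p_{t-j})+\sum_{s=t-j}^{t-1}d(p_s,p_{s+1})+d(p_t,r_t).$$
Summing over $t$ gives $\sum_{t=1}^nd(r_{t-j},r_t)\le2S+jV$. Hence, the expected cost is at most
$$\frac1q\sum_{j=1}^q(2S+jV)+\frac Dq(2S+qV)=\mu_q\,S+\nu_q\,DV,\qquad\text{where }\ \mu_q=2+\frac{2D}q,\quad \nu_q=1+\frac{q+1}{2D}.$$

\textbf{Mixing two periods:}
We have $\mu_q\ge\nu_q$ exactly when $q(q+1)\le2Dq+4D^2$. Thus $\mu_k\ge\nu_k$ and $\mu_{k+1}<\nu_{k+1}$, and there is an $\alpha\in[0,1]$ with
$$\alpha\mu_k+(1-\alpha)\mu_{k+1}=\alpha\nu_k+(1-\alpha)\nu_{k+1}=:c.$$
The algorithm that uses period $k$ with probability $\alpha$, and period $k+1$ otherwise, is $c$-competitive. Moreover, for every
$\theta\in[0,1]$, the number $c$ is the average of $\theta\mu_q+(1-\theta)\nu_q$ over this random period $q$.

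\textbf{Evaluating the ratio:}
Take $\theta=\frac{\ell}{\ell+D}$, with $\ell$ as in Section~\ref{sec:rand}. Then $\theta\mu_q+(1-\theta)\nu_q$ is the
expression~\eqref{eq:period} divided by $\ell+D$. Since $2\ell D=\frac{k(k+1)}2$, that expression equals $\lambda$ for both $q=k$ and $q=k+1$.
By~\eqref{eq:ratio}, we conclude that $c=c_D$.

Finally, take $\theta=\frac12+\frac1{2\sqrt5}$. By the inequality of arithmetic and geometric means, every $q$ satisfies
$$\theta\mu_q+(1-\theta)\nu_q>1+\theta+2\sqrt{\theta(1-\theta)}=\frac{3+\sqrt5}2.$$
Therefore, $c_D>\frac{3+\sqrt5}{2}$ for every $D$.

\end{document}
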